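\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,titlesec}
\usepackage[margin=2cm]{geometry}

\setlist[enumerate]{topsep=0pt,noitemsep,label=\textup{(\roman*)}}
\titleformat{\section}[block]{\filcenter\normalfont\large\bfseries}{\thesection.}{.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{0em}{}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{Main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mD}{\mathbb{D}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mQ}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{f}}}
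\newcommand{\id}[1]{\mathbb{A}_{#1,\mathrm{f}}^{\times}}
\newcommand{\Ag}{\mathsf{A}_g}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Tr}{\mathrm{Tr}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\begin{center}
\textbf{\Large An effective Andr\'e--Oort theorem for Weyl CM points in small families}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{4mm}

\begin{quote}\small
\textbf{Abstract.} Let $V\subset \Ag$ be a subvariety of dimension at most $g/16$. We prove that it contains only a polynomially small proportion of the Galois conjugates of a Weyl CM point. If $V$ is defined over a number field, it follows that the discriminants of its Weyl CM points are bounded by a fixed power of $g^g$, the degree of~$V$ and the degree of the field. The bound is unconditional and effective, and the height of~$V$ does not enter. We apply this to Coleman's problem for families of hyperelliptic curves.
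\end{quote}

\section*{Introduction}

Coleman's conjecture (\cite{Coleman}, Conjecture~6), in its corrected form, predicts that in a given large genus only finitely many curves have a Jacobian with complex multiplication. Tsimerman's proof of the Andr\'e--Oort conjecture~\cite{TsAO} turns this into a question about special subvarieties of the Torelli locus in the moduli space~$\Ag$ of principally polarized abelian varieties. Moonen~\cite{Moonen} reduced that question to three key cases, and a recent preprint of Chen~\cite{Chen} answers it for $g\geq 1000$.

These results give no bound for the CM points that do occur. The same is true of an older theorem~\cite{ChaiOort} about \emph{Weyl CM points}. These are the CM points of the generic kind: the normal closure of their CM field has the largest possible Galois group, $(\mZ/2\mZ)^g\rtimes \mathfrak{S}_g$.

\begin{thm*}[Chai--Oort, Tsimerman]
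For each $g\geq 4$, only finitely many Weyl CM points of~$\Ag$ are Jacobians.
\end{thm*}

We prove a uniform bound for such points on every subvariety of~$\Ag$ whose dimension is small compared with~$g$. Only the subgroup $(\mZ/2\mZ)^g$ is needed, and we call a CM point \emph{sign-generic} if the Galois group contains it (Definition~\ref{def:generic}). For a CM point~$x$, let $\Delta(x)$ be the absolute value of the discriminant of its endomorphism ring. For a closed subvariety $V\subset\Ag$ of pure dimension~$d$, let $\deg(V)=\lambda^d\cdot V^*$, where $V^*$ is the closure of~$V$ in the Baily--Borel compactification and $\lambda$ is the Hodge class.

\begin{Main}
There is an effectively computable absolute constant~$c$ with the following property. Let $g\geq 16$, let $V\subset \Ag$ be a closed complex subvariety of pure dimension at most $g/16$, and let $x\in \Ag(\Qbar)$ be a sign-generic CM point. Then the proportion of the $\Gal(\Qbar/\mQ)$-conjugates of~$x$ that lie on~$V$ is at most
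\[
g^{cg}\cdot \deg(V)\cdot \Delta(x)^{-1/100}.
\]
In particular, if $V$ is defined over a number field~$k$ and $x\in V$, then
\[
\Delta(x)\leq \bigl(g^{cg}\cdot [k:\mQ]\cdot\deg(V)\bigr)^{100}.
\]
\end{Main}

The endomorphism ring may be any order, so the theorem applies to whole isogeny classes. If the discriminant of a sign-generic CM field exceeds the last bound, no abelian variety with multiplication by that field is isogenous to a point of~$V$. For Coleman's problem we obtain, for instance, the following.

\begin{cor*}
Let $1\leq d\leq g/16$, and let $f\in\mQ[X,T_1,\ldots,T_d]$ have degree at most $2g+2$ in~$X$ and total degree at most $e\geq 1$ in the~$T_i$. Suppose that, for some $t\in\mC^d$, the curve $Y^2=f(X,t)$ has genus~$g$ and its Jacobian is a sign-generic CM point~$x$. Then $\Delta(x)\leq (ge)^{c'g}$, where $c'$ is an effectively computable absolute constant.
\end{cor*}

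Effective cases of the Andr\'e--Oort conjecture were obtained by K\"uhne~\cite{Kuhne} and by Bilu, Masser and Zannier~\cite{BMZ} for curves in a product of two modular curves, and by Binyamini and Masser~\cite{BM} for non-compact curves in Hilbert modular varieties. Effective point counting~\cite{Binyamini} provides a general method. These bounds depend on the height of the subvariety. The method of Hecke correspondences~\cite{KY} works with degrees, but it uses the generalized Riemann hypothesis.

Our proof uses neither point counting nor Hecke correspondences. Put $R=\Delta(x)^{1/2g}$. The Galois orbit of~$x$ breaks up into sets of at least about $R^{g/3}$ points. A Liouville inequality shows that the points in one such set have mutual distance at least about~$R^{-2}$, and a variety of dimension~$d$ has room for only about $R^{4d}$ points that are so far apart. The separation of torus orbits by means of discriminants is an idea of Linnik, developed in~\cite{ELMV}. The use of the Galois symmetry of matrix coefficients for this purpose is due to Khayutin~\cite{Khayutin}, who applies it to entropy bounds. Repulsion of CM points was combined with volume estimates by Bakker and Tsimerman~\cite{BT}. Lower bounds for Galois orbits of Weyl CM points are known from \cite{TsBS} and~\cite{UY}; we derive the form we need, with an exponent that stays away from zero as $g$ grows.

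The Main Theorem falls short of an effective form of Coleman's conjecture. It concerns only sign-generic points, and it does not apply to the whole Torelli locus, which has dimension $3g-3$. Nor does it settle the Coleman--Oort conjecture in any new genus. In the last section we show that some linear restriction on $\dim(V)$ is unavoidable: the theorem is false in dimension~$g$.

\section{Sign-generic CM points}

\subsection{}
\label{ssec:notation}
Let $E$ be a CM field of degree $2g\geq 4$, with maximal totally real subfield~$F$. Let $\Sigma$ be the set of embeddings $E\to\mC$, let $L\subset\mC$ be the field generated by their images, and put $G=\Gal(L/\mQ)$. The group~$G$ acts faithfully and transitively on~$\Sigma$, complex conjugation is central in it, and $|G|\leq 2^g g!$. For $\sigma\in\Sigma$, let $\epsilon_\sigma$ be the permutation of~$\Sigma$ that exchanges $\sigma$ and~$\bar\sigma$ and fixes all other elements. We write $D_E$ and~$D_F$ for the absolute values of the discriminants, and $\Nm$ for the absolute norm of an ideal or an element.

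A $\mQ$-linear map $\gamma\colon E\to E$ has a matrix $(c_{\sigma\tau})$, defined by $\sigma(\gamma v)=\sum_{\tau\in\Sigma} c_{\sigma\tau}\,\tau(v)$. As $\gamma$ is a sum of maps of the form $v\mapsto \Tr_{E/\mQ}(bv)\cdot a$, the entries lie in~$L$, and
\begin{equation}
\label{eq:equivariant}
\rho(c_{\sigma\tau})=c_{\rho\sigma,\rho\tau}\qquad\text{for all $\rho\in G$.}
\end{equation}

\begin{definition}
\label{def:generic}
The field~$E$ is \emph{sign-generic} if $\epsilon_\sigma\in G$ for every $\sigma\in\Sigma$. A point of~$\Ag(\mC)$ is a \emph{sign-generic CM point} if the endomorphism algebra of the corresponding abelian variety contains a sign-generic CM field of degree~$2g$.
\end{definition}

Given a CM type $\Phi\subset\Sigma$, we call a pair $(\sigma,\tau)$ \emph{mixed} if exactly one of $\sigma$ and~$\tau$ lies in~$\Phi$.

\begin{lemma}
\label{lem:mixed}
Suppose $E$ is sign-generic.
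\begin{enumerate}
\item If $\sigma\neq\tau$, the pair $(\rho\sigma,\rho\tau)$ is mixed for at least half of the elements $\rho\in G$.
\item The only roots of unity in~$E$ are~$\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\tau=\bar\sigma$, the pair is always mixed. Otherwise, replacing $\rho$ by~$\rho\epsilon_\tau$ leaves $\rho\sigma$ unchanged and replaces $\rho\tau$ by its complex conjugate.

(ii) For a root of unity~$\zeta\in E$, the subfield $\mQ(\tau\zeta)\subset L$ is independent of~$\tau$. Taking $\tau\neq\sigma,\bar\sigma$, we see that $\epsilon_\sigma$ is trivial on this field. Hence $\sigma\zeta$ is real.
\end{proof}

\subsection{}
\label{ssec:packet}
From here to the end of Section~\ref{sec:size} we fix a sign-generic CM point~$x$, with field~$E$ and CM type~$\Phi$. Its abelian variety is $E_\mR/\Lambda$, where $\Lambda\subset E$ is a lattice and $E_\mR=E\otimes_\mQ\mR$ carries the complex structure~$J$ given by~$\Phi$.

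A $\mQ$-linear map $\gamma\colon E\to E$ commutes with~$J$ if and only if $c_{\sigma\tau}=0$ for all mixed pairs. By~\eqref{eq:equivariant} and Lemma~\ref{lem:mixed}(i) its matrix is then diagonal, so $\gamma$ is multiplication by an element of~$E$. Thus the endomorphism ring of~$x$ is an order $O\subset O_E$. The Rosati involution is complex conjugation, and it preserves~$O$ because the polarization is principal. Put
\[
n=[O_E:O],\qquad \Delta=\Delta(x)=n^2D_E,\qquad R=\Delta^{1/2g}.
\]
The Riemann form is $\psi(v,w)=\Tr_{E/\mQ}(\xi v\bar w)$ for some $\xi\in E$ with $\bar\xi=-\xi$, and $\Lambda$ is self-dual for~$\psi$. The associated norm on~$E_\mR$ is given by
\begin{equation}
\label{eq:norm}
\|v\|^2=\sum_{\sigma\in\Sigma}|\sigma\xi|\cdot|\sigma v|^2 .
\end{equation}

Let $U$ be the $\mQ$-torus of elements $t\in E^\times$ with $t\bar t=1$. For $t\in U(\Af)$, the lattice~$t\Lambda$ is again self-dual, and $(E_\mR/t\Lambda,J,\psi)$ defines a point $x_t\in\Ag(\mC)$. The stabilizer of~$\Lambda$ is $K=U(\Af)\cap \widehat{O}^\times$. By what we have just seen, an isomorphism between $x_t$ and~$x_{t'}$ is given by an element of~$U(\mQ)$. The points~$x_t$ are therefore in bijection with the finite group
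\[
C=U(\Af)/U(\mQ)K .
\]
Write $\varphi(z)=z/\bar z$. By Hilbert's Theorem~90, $\varphi$ maps $E^\times$ onto~$U(\mQ)$ and $\id{E}$ onto~$U(\Af)$.

\begin{proposition}
\label{prop:reciprocity}
There is a subgroup $H\subset\Gal(\Qbar/\mQ)$, depending only on~$E$, such that the $H$-orbit of~$x$ consists of points of the form~$x_t$ and has at least $|C|/(2^gg!)$ elements.
\end{proposition}

\begin{proof}
Fix $\sigma_0\in\Sigma$, use it to view $E$ as a subfield of~$L$, and put $\epsilon=\epsilon_{\sigma_0}$. The reflex norm, composed with the norm from~$L$ to the reflex field, is the map
\[
r_\Phi\colon \id{L}\to\id{E},\qquad r_\Phi(y)=\prod_{\rho\in G,\ \rho\sigma_0\in\Phi}\rho^{-1}(y).
\]
If $a\in\id{L}$ has norm~$1$ over~$\mQ$, then $r_\Phi(a)\in U(\Af)$. By the main theorem of complex multiplication (\cite{Shimura}, Theorem~18.6), an element of $\Gal(\Qbar/L)$ that induces the Artin symbol of~$a$ on~$L^{\mathrm{ab}}$ then sends $x$ to~$x_t$, with $t=r_\Phi(a)^{-1}$.

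Let $H$ consist of the automorphisms that arise in this way from the id\`eles $a=y/\epsilon(y)$, for $y\in\id{L}$. We have $r_\Phi(\epsilon y)=r_{\epsilon\Phi}(y)$, and the types $\Phi$ and~$\epsilon\Phi$ differ only in the pair $\{\sigma_0,\bar\sigma_0\}$. Hence
\[
r_\Phi\bigl(y/\epsilon(y)\bigr)=\varphi\bigl(\Nm_{L/E}(y)\bigr)^{\pm1},
\]
where the sign depends only on whether $\sigma_0\in\Phi$. By class field theory, $E^\times\cdot\Nm_{L/E}(\id{L})$ has index at most $[L:E]\leq 2^gg!$ in~$\id{E}$. The $H$-orbit of~$x$ thus corresponds to a subgroup of~$C$ of at most this index.
\end{proof}

The lattice~$\Lambda$ need not be an invertible $O$-module. The next lemma makes up for this.

\begin{lemma}
\label{lem:generator}
Let $k$ be a number field, $M\subset k$ a lattice, and $p$ a prime number. There is a finite unramified extension~$W$ of~$\mZ_p$ such that $M\otimes W$ contains a generator of the $(O_k\otimes W)$-module $O_kM\otimes W$.
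\end{lemma}

\begin{proof}
The module $M'=O_kM\otimes W$ is free of rank one over the ring $O_k\otimes W$, which has at most $[k:\mQ]$ maximal ideals~$\fm$. An element generates~$M'$ if it lies in none of the~$\fm M'$. Each $\fm M'$ meets $M\otimes W$ in a proper $W$-submodule containing $p(M\otimes W)$. If the residue field of~$W$ has more than $[k:\mQ]$ elements, these submodules do not cover $M\otimes W$.
\end{proof}

\subsection{}
Let $\fa=O_E\Lambda$. If $v\in\Lambda\otimes W$ generates $\fa\otimes W$, then $\Lambda\otimes W$ contains $(O\otimes W)v$. Comparing lengths over~$W$, for every~$p$, we find that $[\fa:\Lambda]\leq n$. The self-duality of~$\Lambda$ gives $\Nm(\xi)\,\Nm(\fa)^2D_E\,[\fa:\Lambda]^2=1$. Consequently,
\begin{equation}
\label{eq:hull}
\Nm(\xi)\,\Nm(\fa)^2\geq \Delta^{-1}.
\end{equation}

\section{The distance between conjugate points}

\begin{proposition}
\label{prop:separation}
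Let $t,t'\in U(\Af)$, and let $\gamma\colon E\to E$ be a $\mQ$-linear map that preserves~$\psi$ and satisfies $\gamma(t\Lambda)=t'\Lambda$. Write its operator norm with respect to~\eqref{eq:norm} as $\exp(\delta)$. If $\delta\leq \frac23R^{-2}$, then $\gamma\in U(\mQ)$.
\end{proposition}

\begin{proof}
It suffices to show that the matrix of~$\gamma$ is diagonal. Suppose $c_{\sigma\tau}\neq0$ for some $\sigma\neq\tau$. We estimate the norm of this number in two ways.

As $t\Lambda$ is self-dual, we can write $\gamma(v)=\sum_j\psi(v,b_j)\,a_j$ with $a_j\in t'\Lambda$ and $b_j\in t\Lambda$. Then
\[
c_{\sigma\tau}=\tau(\xi)\sum_j\sigma(a_j)\,\bar\tau(b_j)
\]
is a nonzero element of the fractional ideal $\tau(\xi)\,\sigma(t'\fa)\,\bar\tau(t\fa)\,O_L$. The ideals $t\fa$ and~$t'\fa$ have the same norm as~$\fa$, so \eqref{eq:equivariant} and~\eqref{eq:hull} give
\begin{equation}
\label{eq:Liouville}
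\prod_{\rho\in G}|c_{\rho\sigma,\rho\tau}|\geq\bigl(\Nm(\xi)\,\Nm(\fa)^2\bigr)^{|G|/2g}\geq R^{-|G|}.
\end{equation}

Extend~\eqref{eq:norm} to a hermitian norm on $E\otimes\mC=\mC^\Sigma$. In the orthonormal basis obtained by rescaling the standard one, $\gamma$ has entries $u_{\sigma\tau}=|\sigma\xi|^{1/2}|\tau\xi|^{-1/2}c_{\sigma\tau}$. Because $G$ is transitive on~$\Sigma$, the product in~\eqref{eq:Liouville} is unchanged if we replace the $c_{\rho\sigma,\rho\tau}$ by the~$u_{\rho\sigma,\rho\tau}$.

Now take a Cartan decomposition $\gamma=k_1ak_2$ in the real symplectic group. The $k_i$ are isometries that commute with~$J$, and in suitable unitary coordinates on $(E_\mR,J)$ the element~$a$ is given by
\[
z_j\mapsto \cosh(\delta_j)\,z_j+\sinh(\delta_j)\,\bar z_j\qquad\text{with $0\leq\delta_j\leq\delta$.}
\]
So the $J$-linear part of~$\gamma$ has norm at most $\cosh(\delta)$, and the antilinear part has norm at most $\sinh(\delta)$. The entries of~$\gamma$ at mixed pairs are entries of the antilinear part, and the others are entries of the linear part. By Lemma~\ref{lem:mixed}(i), the product in~\eqref{eq:Liouville} is therefore at most $\bigl(\sinh(\delta)\cosh(\delta)\bigr)^{|G|/2}$.

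It follows that $\sinh(2\delta)\geq 2R^{-2}$. But $R\geq1$ and $\sinh$ is convex on $[0,\infty)$, so our assumption gives $\sinh(2\delta)\leq\sinh(4/3)\,R^{-2}<2R^{-2}$, a contradiction.
\end{proof}

\subsection{}
\label{ssec:domain}
Let $\mD$ be the space of complex structures on~$E_\mR$ that are polarized by~$\psi$. We use the Harish-Chandra embedding centred at~$J$ to identify it with the domain of symmetric complex $g\times g$ matrices~$Z$ such that $1-Z\bar Z>0$. If $Z$ has operator norm~$s$, then $Z=h_Z\cdot0$ for a real symplectic transformation~$h_Z$ such that $h_Z$ and~$h_Z^{-1}$ have operator norm $\exp(\artanh s)$.

For $t\in U(\Af)$, let $\pi_t\colon\mD\to\Ag(\mC)$ be the uniformization defined by the lattice~$t\Lambda$. Then $\pi_t(0)=x_t$. Further, $\pi_t(Z)=\pi_{t'}(Z')$ if and only if $Z'=\gamma Z$ for a symplectic~$\gamma$ with $\gamma(t\Lambda)=t'\Lambda$.

Let $\omega$ be the Chern form of the Hodge metric on~$\lambda$. For a closed subvariety $V\subset\Ag$ of pure dimension~$d$ we have $\int_V\omega^d=\deg(V)$. Indeed, after passing to a neat level and a resolution with normal crossings at the boundary, the Chern forms of a Hodge bundle compute the Chern numbers of its canonical extension (\cite{Kollar}, Section~5). On~$\mD$ we have
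\begin{equation}
\label{eq:form}
\pi_t^*\omega=\frac{i}{2\pi}\,\Tr\bigl((1-Z\bar Z)^{-1}dZ\wedge(1-\bar ZZ)^{-1}d\bar Z\bigr)\ \geq\ \frac{i}{2\pi}\,\Tr\bigl(dZ\wedge d\bar Z\bigr).
\end{equation}

\begin{proposition}
\label{prop:packing}
A closed complex subvariety $V\subset\Ag$ of pure dimension~$d$ contains at most $(2R)^{4d}\deg(V)$ of the points~$x_t$.
\end{proposition}

\begin{proof}
Let $r=(2R)^{-2}$, and let $B\subset\mD$ be the euclidean ball given by $\Tr(Z\bar Z)<r^2$. Let $t$ run through a set of representatives for~$C$. We claim that the maps $\pi_t|_B$ are injective and have disjoint images.

Suppose $\pi_t(Z)=\pi_{t'}(Z')$ with $Z,Z'\in B$, and write $Z'=\gamma Z$ as in~\ref{ssec:domain}. Then $h_{Z'}^{-1}\gamma h_Z$ fixes~$0$ and is therefore an isometry of~$E_\mR$. As $r\leq 1/4$, the logarithm of the norm of~$\gamma$ is at most
\[
2\artanh(r)\leq \frac{2r}{1-r^2}\leq\frac{8}{15}R^{-2}.
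\]
Proposition~\ref{prop:separation} gives $\gamma\in U(\mQ)$, and hence $t=t'$. Now $\gamma$ is a unit of~$O$ with $\gamma\bar\gamma=1$, so it is a root of unity. By Lemma~\ref{lem:mixed}(ii) we get $\gamma=\pm1$ and $Z=Z'$. This proves the claim.

Thus each $\pi_t$ maps~$B$ isomorphically onto an open subset of~$\Ag(\mC)$. If $x_t\in V$, then $B\cap\pi_t^{-1}(V)$ is a closed analytic subset of~$B$, of pure dimension~$d$, that passes through the centre. By Lelong's inequality, its euclidean volume is at least that of a $d$-dimensional linear section through the centre. In view of~\eqref{eq:form}, this gives $\int_{V\cap\pi_t(B)}\omega^d\geq r^{2d}$. The proposition follows by summing over~$t$.
\end{proof}

\section{The number of conjugates}
\label{sec:size}

\subsection{}
Let $\fd\subset O_F$ be the relative discriminant of~$E/F$, so that $D_E=D_F^2\,\Nm(\fd)$, and let $\nu$ be the number of primes that divide~$\fd$. Let $S$ be the set of primes of~$F$ that lie below a prime dividing the conductor of~$O$, and let $s=|S|$. Put
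\[
O^+=O\cap O_F,\qquad n^+=[O_F:O^+],\qquad m=n/n^+ .
\]
Finally, let $K_0=U(\Af)\cap\widehat{O}_E^\times$. By Lemma~\ref{lem:mixed}(ii) we have $U(\mQ)\cap K_0=\{\pm1\}\subset K$, whence
\begin{equation}
\label{eq:product}
|C|=\bigl[U(\Af):U(\mQ)K_0\bigr]\cdot[K_0:K].
\end{equation}

\begin{lemma}
\label{lem:disc}
We have $\Delta\leq (D_E/D_F)^3\,m^6$.
\end{lemma}

\begin{proof}
Let $M\subset M_0$ be the images of $O\subset O_E$ under the map $z\mapsto z-\bar z$. The kernels are $O^+$ and~$O_F$, so $[M_0:M]=m$. Locally on~$O_F$ we can write $O_E=O_F[w]$, and then $M_0=O_F\cdot(w-\bar w)$. Hence $M_0$ is an invertible $O_F$-module with $M_0\cdot M_0=\fd$. As $O$ is stable under conjugation, we have $M\subset O$, and so the additive group $M\cdot M$ generated by products is contained in~$O^+$.

We claim that $[\fd:M\cdot M]\leq m^2$. Fix a prime~$p$, apply Lemma~\ref{lem:generator} to the lattice $\xi M\subset F$, and tensor all modules with~$W$. There is then an element $\mu\in M$ with $O_F\mu\supset M$. In the chain
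\[
\mu M\ \subset\ \mu M_0\ \subset\ M_0\cdot M_0 ,
\]
the first step has the length of $M_0/M$. The second has the length of $M_0/O_F\mu$, which is no larger. Since $\mu M\subset M\cdot M$, the claim follows.

We conclude that $n^+\leq\Nm(\fd)\,m^2$. Therefore
\[
\Delta=D_F^2\,\Nm(\fd)\,(mn^+)^2\leq D_F^2\,\Nm(\fd)^3m^6\leq(D_E/D_F)^3m^6 .\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:local}
We have $[K_0:K]\geq 2^{-g}\,16^{-s}\,m$.
\end{lemma}

\begin{proof}
Outside~$S$ the completions of $O$ and~$O_E$ agree. In this proof we therefore replace $O_F$ and~$O_E$ by the products of their completions at the primes in or above~$S$. We replace $O$ and~$O^+$ by their closures in these rings, and $K_0$ and~$K$ by their $S$-components. No index changes.

In a compact semilocal ring, the units make up a proportion $\prod_\fm(1-1/\Nm\fm)$ of the additive Haar measure. The ring~$O_E$ has at most~$2s$ maximal ideals, and $O^+$ has at most~$s$. Hence
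\[
[O_E^\times:O^\times]\geq 4^{-s}n\qquad\text{and}\qquad [O_F^\times:(O^+)^\times]\leq 2^sn^+ .
\]
The kernels of~$\varphi$ on $O_E^\times$ and~$O^\times$ are $O_F^\times$ and~$(O^+)^\times$. It follows that
\[
[K_0:\varphi(O^\times)]\geq[\varphi(O_E^\times):\varphi(O^\times)]\geq 8^{-s}m .
\]

We have $K^2=\varphi(K)\subset\varphi(O^\times)\subset K$, so it remains to show that $[K:K^2]\leq 2^{g+s}$. The group~$K$ is the product of a finite abelian group and finitely many groups $\mZ_p^{a_p}$, with $a_p\leq\dim(U)=g$. An element~$u$ of its $2$-torsion satisfies $u=\bar u$, so it has a component $\pm1$ at each prime in~$S$. The finite factor thus contributes at most~$2^s$ to the index, and the other factors at most~$2^g$.
\end{proof}

\begin{lemma}
\label{lem:primes}
For every real number $y\geq2$, both $\nu$ and~$s$ are at most $gy+\log(\Delta)/\log(y)$.
\end{lemma}

\begin{proof}
At most $gy$ primes of~$F$ have residue characteristic $\leq y$. As $\Nm(\fd)\leq\Delta$, this gives the bound for~$\nu$.

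Let $\fm$ be a maximal ideal of~$O$ that contains the conductor. Let $p$ be its residue characteristic, and let $\mathfrak{P}_1,\ldots,\mathfrak{P}_j$ be the primes of~$O_E$ above it. The module $(O_E/O)_\fm$ is nonzero, and it surjects onto $\bigl(\prod_i O_E/\mathfrak{P}_i\bigr)/(O/\fm)$. Its order is therefore at least $p^{\max(1,j-1)}\geq p^{j/2}$. Taking the product over all~$\fm$, we see that at most $\log(n^2)/\log(y)$ primes in~$S$ have residue characteristic~$>y$. Finally, $n^2\leq\Delta$.
\end{proof}

\begin{proposition}
\label{prop:size}
For every $\varepsilon>0$ there is an effectively computable constant~$c_1$, depending only on~$\varepsilon$, such that
\[
|C|\geq g^{-c_1g}\cdot\Delta^{\frac16-\frac1{2g}-\varepsilon}.
\]
\end{proposition}

\begin{proof}
For $z\in\id{E}$, we have $\varphi(z)\in K_0$ if and only if the ideal of~$z$ is stable under conjugation. The first factor in~\eqref{eq:product} is thus the index, in the class group of~$E$, of the subgroup represented by such ideals. Every such ideal is the product of an ideal of~$F$ and some distinct ramified primes. Hence this index is at least $2^{-\nu}h_E/h_F$, where $h_E$ and~$h_F$ are the class numbers.

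Let $\kappa_E$ and~$\kappa_F$ be the residues at~$1$ of the Dedekind zeta functions. The class number formula gives
\[
h_E/h_F\geq(2\pi)^{-g}\,(D_E/D_F)^{1/2}\,\kappa_E/\kappa_F .
\]
Together with Lemmas \ref{lem:disc} and~\ref{lem:local}, this yields
\[
|C|\geq(4\pi)^{-g}\cdot2^{-\nu}\,16^{-s}\cdot\Delta^{1/6}\cdot\kappa_E/\kappa_F .
\]

By theorems of Stark~\cite{Stark} and Louboutin~\cite{Louboutin}, respectively,
\[
\kappa_E\geq\frac{c_0}{2g\cdot(2g)!\cdot D_E^{1/2g}}\qquad\text{and}\qquad \kappa_F\leq\Bigl(\frac{\mathrm{e}\,\log D_F}{2(g-1)}\Bigr)^{g-1},
\]
where $c_0>0$ is an effectively computable absolute constant. Both bounds are unconditional. The second implies $\kappa_F\leq\varepsilon^{1-g}D_F^{\varepsilon/2}$. We may assume $\varepsilon\leq1$, and then Lemma~\ref{lem:primes}, with $y=32^{2/\varepsilon}$, gives $2^\nu16^s\leq 32^{gy}\Delta^{\varepsilon/2}$. As $D_F\leq D_E\leq\Delta$ and $g\geq2$, the proposition follows.
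\end{proof}

\section{Proofs of the main results}

\subsection{} \emph{Proof of the Main Theorem.}
Let $d=\dim(V)$, and let $E$ be the CM field of~$x$. All conjugates of~$x$ have isomorphic endomorphism rings. So the preceding results apply to each of them, with the same field~$E$ and the same value of~$\Delta$.

Partition the conjugates into orbits under the group~$H$ of Proposition~\ref{prop:reciprocity}. By Propositions \ref{prop:reciprocity} and~\ref{prop:size}, each orbit has at least
\[
(2^gg!)^{-1}\,g^{-c_1g}\,\Delta^{\frac16-\frac1{2g}-\varepsilon}
\]
elements. By Proposition~\ref{prop:packing}, at most $2^{4d}\Delta^{2d/g}\deg(V)$ of these lie on~$V$. As $4d\leq g$, the proportion of the conjugates that lie on~$V$ is at most
\[
g^{(c_1+3)g}\cdot\deg(V)\cdot\Delta^{-\eta},\qquad\text{where}\quad \eta=\frac16-\frac{4d+1}{2g}-\varepsilon .
\]
For $g\geq16$ and $d\leq g/16$ we have $(4d+1)/2g\leq 5/32$, and hence $\eta\geq 1/96-\varepsilon$. The choice $\varepsilon=1/2400$ gives the first assertion.

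If $V$ is defined over~$k$ and contains~$x$, it contains the $\Gal(\Qbar/k)$-orbit of~$x$. The proportion is then at least $1/[k:\mQ]$, which gives the second assertion. \qed

\subsection{} \emph{Proof of the Corollary.}
The equation $Y^2=f(X,T)$ defines a family of curves of genus~$g$ over a non-empty open subset of affine $d$-space over~$\mQ$. Let $V\subset\Ag$ be the closure of its image. Then $V$ is defined over~$\mQ$ and is geometrically irreducible, of dimension $d'\leq d$.

Choose an even integer~$w$ such that the Siegel modular forms of weight~$w$ embed the Baily--Borel compactification in a projective space. By Igusa~\cite{Igusa}, such a form, evaluated on a hyperelliptic Jacobian with the basis of differentials $X^idX/Y$, is a homogeneous polynomial of degree $wg/2$ in the coefficients of the equation. Thus $V^*$ is the closure of the image of a rational map given by polynomials in~$T$ of degree at most $wge/2$. Restricting this map to a general affine subspace of dimension~$d'$ and applying B\'ezout's theorem, we find $w^{d'}\deg(V)\leq(wge/2)^{d'}$. So $\deg(V)\leq(ge)^{g/16}$, and the Main Theorem gives the result with $c'=100c+7$. \qed

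\section{The restriction on the dimension}

The constant $1/16$ is not optimal: the exponent~$\eta$ above can be made positive as soon as $g>12d+3$. However, it cannot be replaced by~$1$.

\begin{proposition}
For every $g\geq2$ there is a subvariety of~$\Ag$ of dimension~$g$, defined over a number field, that contains Weyl CM points~$x$ with $\Delta(x)$ arbitrarily large.
\end{proposition}

\begin{proof}
Let $F$ be a totally real field of degree~$g$ whose normal closure has Galois group~$\mathfrak{S}_g$, and let $\sigma_1,\ldots,\sigma_g$ be its real embeddings. Let $V$ be the image in~$\Ag$ of the Hilbert modular variety of principally polarized abelian varieties with multiplication by~$O_F$. It has dimension~$g$ and is defined over a number field.

Let $p$ be an odd prime that splits completely in~$F$. Choose a totally positive $a\in F$ that has valuation~$1$ at one prime above~$p$ and valuation~$0$ at the others. The point $\bigl(i\sqrt{\sigma_1(a)},\ldots,i\sqrt{\sigma_g(a)}\bigr)$ in the product of $g$ upper half planes gives a point $x\in V$ with complex multiplication by $E=F(\sqrt{-a})$. An inertia group at~$p$ acts trivially on the normal closure of~$F$, and it changes the sign of exactly one of the numbers $\sqrt{-\sigma_j(a)}$. So $G$ contains one of the~$\epsilon_\sigma$, and by transitivity it contains them all. Hence $x$ is a Weyl CM point. As $p$ ramifies in~$E$ we have $\Delta(x)\geq p$, and $p$ may be taken arbitrarily large.
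\end{proof}

The Torelli locus has dimension greater than~$g$. A bound for its Weyl CM points must therefore use more about it than its dimension and its degree.

\end{document}
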